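# The Complexity of Dissecting a Polygon into a Square

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for some constant $k$, no algorithm can decide whether a given simple polygon of area one can be cut into $k$ pieces that reassemble into the unit square. The result holds whether the pieces may be rotated and reflected or only translated, and whether the cuts are polygonal or curved. Bosboom et al. proved NP-hardness when the target is a second, nonconvex input polygon, and left decidability open. We also show that the number of vertices needed in an optimal dissection into a square has no computable bound.

## 1 Introduction

Every polygon can be cut into finitely many pieces that reassemble into a square. This is the Wallace–Bolyai–Gerwien theorem, and doing it with few pieces is an old pursuit [7]. The best-known example is Dudeney's four-piece dissection of the equilateral triangle.

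Showing that a number of pieces is optimal is much harder. Tarski [13] raised the question in 1931 and studied it for a rectangle and a square. Dudeney's dissection was proved optimal only recently, for polygonal pieces that are not turned over [6]. One obstacle is that a bound on the number of pieces gives no evident bound on their complexity.

We show that there is no general method: dissection into a square is undecidable, even for a fixed number of pieces.

The square target is the main difficulty. Hardness proofs use narrow parts of the target to control where pieces go, and a square has none. We force most of the pieces to assemble into a frame that leaves cavities of our choosing. The remaining pieces then have to solve a Diophantine equation inside the cavities.

**Dissections into a square.** Cohn [4] and Kranakis, Krizanc and Urrutia [9] found the order of growth of the optimal number of pieces for long triangles and for regular polygons, respectively. Exact lower bounds concern very few pieces. Besides [6], Kiss, Lángi and Pejó [8] show that a regular polygon with at least five sides has no two-piece dissection into a rectangle.

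**Complexity of dissection.** The closest earlier result is by Bosboom et al. [2]. For two simple orthogonal polygons, they prove that the minimum number of pieces is NP-hard to compute, and to approximate within $1+1/1080-\varepsilon$. Their target is a comb that depends on the instance. Whether the problem is decidable was left open there and is raised again in [6]. We know of no earlier hardness result for a square target. We borrow from [2] the device of spacing the parts of the source and of the target at different scales.

**Arithmetic in geometry.** We encode real variables by objects that slide along segments, and connect them by wires and constraint gadgets, as in hardness proofs for the existential theory of the reals [1, 10]. Integers come from staircase cuts. Such cuts are classical [7], and cuts of unbounded complexity appear in a note of Rote [12]. We multiply by letting one number of repetitions scale two different quantities. A similar idea is used for word equations with letter counting [3].

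### 1.1 Our Contributions

A *piece* is a nonempty compact connected set that is the closure of its interior. Pieces *tile* a set if they have it as their union and their pairwise intersections have area zero. A *$k$-piece dissection* of $P$ into $Q$ is a tiling of $P$ by at most $k$ pieces, with an isometry for each piece, such that the images tile $Q$. It is *tame* if the pieces are simple polygons with rational vertices and the isometries are translations.

> **$k$-Piece Squaring**
>
> **Input:** A simple polygon $P$ with rational vertices and area 1.
>
> **Question:** Is there a $k$-piece dissection of $P$ into $S=[0,1]^2$?

**Theorem 1.** *There is a constant $k$ for which $k$-Piece Squaring is undecidable.*

This follows by applying the next theorem to the halting set. The theorem covers every notion of dissection between the tame and the general one.

**Theorem 2.** *Let $E$ be a recursively enumerable set of positive integers. There are a number $k$ and a computable sequence of simple rational polygons $P_N$, of area 1 and with a bounded number of vertices, such that:*

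- *if $N\in E$, then $P_N$ has a tame $k$-piece dissection into $S$;*
- *if $N\notin E$, then $P_N$ has no $k$-piece dissection into $S$.*

We reduce from the following problem.

**Definition (Proportions).** An instance has real variables of two sorts, *horizontal* and *vertical*, each ranging over the open interval $(0,1/2)$. Its constraints have the forms
$$v=c,\qquad v+v'=v'',\qquad a'/a=b'/b\in\{1,2,3,\dots\}.$$
Here $c\in(0,1/2)$ is rational, the variables $v,v',v''$ have the same sort, $a,a'$ are horizontal, and $b,b'$ are vertical.

**Theorem 3.** *For every recursively enumerable $E$ there are instances $\Phi_N$ of Proportions, identical except for one constraint $v=1/(4N)$, such that $\Phi_N$ has a rational solution if $N\in E$ and no solution otherwise.*

The proof is in Appendix A.

## 2 Staircase Cuts

We first isolate the source of integrality. It is a cut that climbs to a plateau by steps of width $a$ and height $b$, and then descends again. Let $\chi$ be the indicator function of $[1,4]$. Throughout the paper, equations between functions hold almost everywhere.

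**Lemma 1.** *Let $a,a',b,b'\in(0,1/2)$. Suppose that $h$ vanishes outside $[0,5]$, equals $b'$ on $[2,3]$, and satisfies*
$$h(t)=h(t-a)+b\,\chi(t-a)-b\,\chi(t-a-a').\tag{1}$$
*Then $a'/a=b'/b$, and this ratio is an integer.*

*Proof.* Put $J=[1+a,\,1+a+a')\subset[1,2]$. For $t<3$, equation (1) reads $h(t)-h(t-a)=b\,\mathbf 1_J(t)$. Summing over $t,t-a,t-2a,\dots$ gives
$$b'=b\cdot|(t+a\mathbb Z)\cap J|\qquad\text{for almost all }t\in[2,3].$$
If $a'/a$ were not an integer, this count would take two different values on sets of positive measure. So $a'/a$ is an integer, and the count equals it. ∎

## 3 Undecidability

We now prove Theorem 2. We express $\Phi_N$ by a system of sliding bars, turn that system into two families of polygons, and build a frame around one of them.

**Bars and links.** A *horizontal bar* of integer width $w\ge2$ and large length $\lambda$ is the polygon
$$\big([-\lambda,0]\times[-w,0]\big)\ \cup\ \big([-\lambda-50,-\lambda]\times[-1,0]\big).$$
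It has $w$ rows of height 1, and the top row ends in a spike. Certain unit segments of its boundary are *ports*:

- The *head ports* are the right ends of the rows.
- The *tail ports* are the left ends of the rows.
- The *flank ports* lie on the top side in groups of five consecutive segments. The first group is at distance 100 from the head, and successive groups are 100 apart.

A *vertical bar* is the mirror image of a horizontal one in the line $x=y$. Ports are parametrized by $t\in[0,1]$ in the direction of increasing $x$ or $y$.

A *link* goes from a port to a port with the same outward normal. It has a rational *offset* $c\in[-2,2]$, which is 0 unless stated otherwise. At most one link leaves each port and at most one enters it.

Give each bar a real *shift* $s$ and each link a bounded measurable *profile* $\varphi:[0,1]\to\mathbb R$. The *output* of a port is the profile of the link leaving it. Its *input* is $\varphi+c$ for the link entering it. A missing link counts as 0. We call this assignment a *state* if each bar satisfies:

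- **(H)** $\mathrm{out}=\mathrm{in}+s$ at every head port.
- **(T)** $\mathrm{out}=\mathrm{in}-s$ at every tail port.
- **(F)** $\mathrm{out}(t)=\mathrm{in}(t-s)$ at every flank group. Here the five functions are concatenated on $[0,5]$ and extended by zero to $\mathbb R$.
- **(N)** No flank port has input at most $-w$ almost everywhere.

Informally, the bar is cut out along the graphs of its inputs, stays connected, and shows its outputs after sliding by $s$. A state is *tame* if the shifts are rational and all inputs and outputs are rational step functions of absolute value less than 2.

**Encoding variables.** A variable $v$ gets two bars $v^+,v^-$ of equal width, horizontal or vertical according to its sort. We link corresponding tail ports in both directions. By (T) the two shifts are opposite, and we call them $v$ and $-v$. Conversely, (T) is met by the profile $-v$ on the links leaving $v^+$ and 0 on the links back.

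Each gadget below takes fresh ports. Together the gadgets use equally many head ports of $v^+$ and $v^-$, at least two, and this number is the width.

**Addition and constant gadgets.** A *wire* through a list of bars takes a head port on each and links consecutive ports. Nothing enters the first port or leaves the last, so the shifts and offsets along a wire sum to zero.

For $v+v'=v''$ we use the wires $(v^+,v'^+,v''^-)$ and $(v^-,v'^-,v''^+)$. For $v=c$ we use $(v^+,v^+)$ with offset $-2c$ and $(v^-,v^-)$ with offset $2c$.

**Range gadget.** Take a new bar of width 2, perpendicular to $v^+$. Link a head port of $v^+$ to one of its flank ports with offset $-2$. Link that flank port to a head port of $v^-$ with offset $2$. The flank input is $v-2$, so (N) says that $v>0$.

A second such bar, with $v^+$ and $v^-$ exchanged and offsets $-3/2$ and $3/2$, enforces $v<1/2$. Both bars have shift 0. On each of them we also link one tail port to itself, so that every bar has links entering and leaving its tail.

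**Staircase gadget.** For the constraint $a'/a=b'/b\in\{1,2,\dots\}$ we use five stations, in this cyclic order:

1. three head ports of $b^+$;
2. a flank group of $a'^-$;
3. three head ports of $b^-$;
4. a flank group of $a'^+$;
5. a flank group of $a^+$.

All these ports face upward. For $i=0,\dots,4$, *track* $i$ links the ports $[i,i+1]$ of the three groups. Tracks 1, 2 and 3 also pass through stations 1 and 3. Every track is a closed cycle except track 2, which starts at a head port of $b'^+$ before station 1 and ends at a head port of $b'^-$ after station 5.

Let $h$ be the output of station 5. The end of track 2 gives $h=b'$ on $[2,3]$, and its start supplies the same value. So station 2 has input $h+b\chi$. Applying (H) and (F) around the cycle gives (1), and Lemma 1 yields the constraint.

Conversely, suppose $a'=na$ and $b'=nb$. After stations $1,\dots,5$ use the functions $b\sum_j\chi(t-ja)$, where $j$ runs over the integers in
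$$[0,n],\quad[-n,0],\quad[-n,-1],\quad[0,n-1],\quad[1,n],$$
respectively. These functions vanish outside $[0,5]$, are less than 1, and satisfy (H) and (F).

The offsets in the whole system sum to zero, and we have shown the following.

**Lemma 2.** *Every state gives a solution of $\Phi_N$. Every rational solution of $\Phi_N$ gives a tame state.*

**From bars to polygons.** We define $k_0$ polygons called *sticks*. They are the bars, together with five sticks $e_1,\dots,e_5$ for each link.

For a link use coordinates $(t,u)$, with $t$ along its ports and $u$ along their normal. The *caps* $e_1,e_3,e_5$ consist of the block $[0,1]\times[0,3]$ and a handle leaving the side $u=3$. The *bases* $e_2,e_4$ consist of the block $[0,1]\times[-3,0]$ and a handle leaving the side $u=-3$. A *handle* is a long straight strip of width at most $1/100$ whose far end is cut horizontally. A small scalene triangle, the *knob*, is attached to one side at its midpoint.

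We glue translates of the sticks into *clusters* in two ways.

- The *source clusters* are $e_1\cup e_2$ and $e_3\cup e_4$ for each link, and each bar together with the caps $e_5$ of the links entering it. Here the block of $e_5$ is changed to $[0,1]\times[-c,3]$, and its side $u=-c$ is glued to the port.
- The *target clusters* are $e_2\cup e_3$ and $e_4\cup e_5$ for each link, and each bar together with the caps $e_1$ of the links leaving it, glued along $u=0$.

Each handle is tilted from the $u$-axis by a positive angle below $1/1000$. It leans downward if this axis is horizontal and leftward otherwise. Along each side of a bar, tilts increase in the direction of leaning. The handles of a cluster therefore diverge, and the cluster is a simple polygon.

The handles of $e_1,e_2,e_5$ start at $t=1/2$. Those of $e_3,e_4$ start $1/4$ further in the direction of leaning, and have larger tilts than those of $e_1,e_2$. Thus
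$$e_1\cap e_3=[0,1]\times[0,3],\qquad e_2\cap e_4=[0,1]\times[-3,0].\tag{2}$$

We choose the tilts, with rational slopes, so that:

- **(G)** No two sticks of a cluster are parallel. No angle between two sticks of a source cluster equals an angle between two sticks of a target cluster.

Up to sign and multiples of $\pi/2$, each such angle is a tilt, or a sum or difference of two tilts. No set of one or two handles occurs in this way in both a source and a target cluster. So (G) excludes only finitely many hyperplanes.

Stick $e$ gets length $\ell_eL+O(1)$, where the $\ell_e$ are distinct and $L$ is large. All coordinates are rational. The constants in $O(1)$ and $\Omega(L)$ depend on neither $L$ nor $N$. Every cluster has a descending handle. So, for generic $\ell_e$, its lowest points form a single horizontal edge at the far end of a handle. We call this edge its *foot*.

Let $Q_0$ be the union of the target clusters, standing on a horizontal line, with gaps larger than the diameter of any source cluster. Let $P_0$ be the union of the source clusters, standing on a horizontal line, with gaps larger than the diameter of $Q_0$. Their areas are equal because the offsets sum to zero. Only two offsets depend on $N$, so $Q_0$ can be chosen independently of $N$.

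We fix $L$ so large that the next two lemmas hold. They are proved in Appendix B.

**Lemma 3.** *Fewer than $k_0$ congruent copies of $Q_0$ always leave more than one unit of the area of $P_0$ uncovered.*

**Lemma 4.** *(a) A tame state gives a tame $k_0$-piece dissection of $P_0$ into $Q_0$.*

*(b) Let $P\supset P_0$ be a polygon in which $P_0$ meets the closure of $P\setminus P_0$ only in the feet. Suppose that $k_0$ pieces in $P$, with pairwise intersections of area zero, cover all points of $P_0$ at height more than 1 above the feet. If they can be moved to tile $Q_0$, then a state exists.*

**Frame gadget.** Shrink $P_0$ and $Q_0$ by a common factor until both have diameter below $1/100$. The units in Lemmas 3 and 4 become fixed positive constants. Stand $Q_0$ inside $S$, near the midpoint of the bottom side.

We will divide the rest of $S$ into $M$ thin *lanes*. Each lane passes close to two opposite corners of $S$, so an uncut lane has very little freedom of placement. Each lane also has tiny area, so cutting a few lanes changes little.

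Let $\eta>0$ be a small rational. The constants in $O(\eta)$ will be independent of $\eta$, $M$ and $N$. Put
$$A=[0,\eta]\times[1-2\eta,1],\qquad T=[\eta,1]\times[1-\eta,1],\qquad \Lambda=[0,\eta]\times[0,1-2\eta].$$
As $d$ runs over $[0,\eta]$, the paths
$$(1,1-d)\to(d,1-d)\to(d,1-2\eta+d)\to(\eta,1-2\eta+d)$$
sweep out $A\cup T$. They end on the segment $I=\{\eta\}\times[1-2\eta,1-\eta]$. The $j$th *hook* is the union of the paths with $(j-1)\eta/M\le d\le j\eta/M$. Its part in $T$ is its *rod*.

Next we break the symmetry of $S$. Let $\tau$ and $\tau'$ be the horizontal and vertical segments of length $1/50$ centred at $(0.6,0.7)$. Set $\tau_{\rm id}=\tau$, and $\tau_\sigma=\sigma^{-1}(\tau')$ for the seven other symmetries $\sigma$ of $S$. These eight *test segments* are disjoint.

Thicken a simple polygonal path through them into a corridor $C$, which starts with the edge $I$ and ends with an edge $I'$. Apart from $I$, the corridor avoids $A\cup T\cup\Lambda\cup Q_0\cup\partial S$. Along each test segment it is a rectangle of width $\eta$, which every path in $C$ from $I$ to $I'$ must traverse lengthwise.

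The closure $R$ of $S\setminus(A\cup T\cup\Lambda\cup C\cup Q_0)$ is a simple polygon. Its boundary contains $I'$ and $I''=[1-2\eta,1-\eta]\times\{0\}$. Identify each of $C$ and $R$ with a rectangle by a rational piecewise linear homeomorphism, so that $I,I'$, respectively $I',I''$, correspond linearly to the vertical sides. Cut the rectangles into $M$ equal horizontal strips, numbered so as to continue the hooks.

Lane $F_j$ is the union of the $j$th hook and the $j$th strips of $C$ and $R$. We add $\Lambda$ to $F_1$. Each part is attached to the previous ones along a single arc, so the lanes are simple polygons. Together with $Q_0$ they tile $S$. Choose $M\ge10$ so large that every lane has area at most $2\eta$. By construction:

- **(L1)** For $j<M$, the rightmost points of $F_j$ form the end of its rod, and the rod meets the rest of $F_j$ only in $A$. For $j>1$, the leftmost points form a longer vertical edge inside $A$.
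- **(L2)** The interior of each lane contains a path that follows each test segment within distance $\eta$.
- **(L3)** $F_1$ contains the four corners of $[0,\frac14]\times[0,1]$ and all points of $S\setminus Q_0$ sufficiently close to $Q_0$.

**Putting it all together.** Translate the lanes into a row, gluing the end of the rod of $F_j$ into the leftmost edge of $F_{j+1}$. Stand $P_0$ on top of the rod of $F_{M-1}$, near its midpoint. By (L1) the result is a simple polygon $P_N$ of area 1. Put $k=M+k_0$.

The lanes and $k$ do not depend on $N$. To obtain $P_N$ we only adjust two caps and the positions of their clusters. So $P_N$ is computable and has boundedly many vertices.

If $N\in E$, translate the lanes back into $S$ and apply Lemmas 2 and 4(a). This gives a tame $k$-piece dissection.

Conversely, consider any $k$-piece dissection of $P_N$ into $S$. Let $S_j$ be the translate of $S$ that carries $F_j$ in the row. Consecutive squares are displaced horizontally by between $1-\eta$ and 1. We describe points near $F_j$ in the coordinates of $S_j$.

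Call a piece *pinned* at $j$ if it contains points within $O(\eta)$ of the corners $(0,1)$ and $(1,0)$ of $S_j$. The images of these points are at distance $\sqrt2-O(\eta)$, so they lie within $O(\eta)$ of opposite corners of $S$. Hence the motion of the piece is $O(\eta)$-close to a symmetry of $S$, and the piece lies within $O(\eta)$ of $S_j$.

*Step 1: each lane has its own piece.* Choose $p_j\in F_j\cap I''$ and a piece $Y_j$ containing $p_j$. If $Y_j\not\subset F_j$, then $Y_j$ meets $F_j\cap A$, by connectivity and (L1), and so it is pinned. In either case $Y_j$ lies within $O(\eta)$ of $S_j$. For $i<j$, the point $p_j$ is at distance at least $1-O(\eta)$ from $S_i$. So the $Y_j$ are distinct. We call the other pieces *extra*. There are at most $k_0$ of them.

*Step 2: almost all lanes are in place.* Call a lane *damaged* if it meets an extra piece. A piece has diameter at most $\sqrt2$ and so meets at most three lanes. Thus at most $3k_0$ lanes are damaged.

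If $F_j$ is undamaged, then $Y_j$ contains all of it, except possibly for points within $O(\eta)$ of a neighbouring square. So $Y_j$ is pinned, and its motion is close to some symmetry $\sigma_j$.

Suppose two undamaged lanes have $\sigma=\sigma_i^{-1}\sigma_j\ne{\rm id}$. By (L2), the images of $Y_i$ and $Y_j$ contain interior paths that follow $\sigma_i(\tau)$ and $\sigma_j(\tau_\sigma)=\sigma_i(\tau')$ within $O(\eta)$. These paths cross, so the images overlap in positive area, which is impossible. Hence all the $\sigma_j$ agree. Applying a symmetry to the assembled square, we may assume that they are the identity.

*Step 3: the extra pieces all meet $P_0$.* Every point of $P_N$ that is not a point of $P_0$ in an extra piece falls under one of three cases:

- It lies in a damaged lane. These lanes have total area at most $6k_0\eta$.
- It lies in $Y_j\cap F_j$ with $F_j$ undamaged. It then lands within $O(\eta)$ of $S\setminus Q_0$.
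- It lies in some $Y_j\setminus F_j$. Then $Y_j$ is pinned and the point is within $O(\eta)$ of $\partial S_j$. So it lands within $O(\eta)$ of $\partial S$.

Together these points fill area $O(\eta)$ of $Q_0$. So the extra pieces carry all but area $O(\eta)$ of $P_0$ into $Q_0$. The same holds for any copy $Q'$ of $Q_0$ displaced by $O(\eta)$. For small $\eta$, Lemma 3 now shows that there are exactly $k_0$ extra pieces, and that each carries a point of $P_0$ into $Q'$.

*Step 4: the cavities are sealed.* Since $F_1$ is far from $P_0$, it is undamaged. So $Y_1$ contains all the points listed in (L3). A $\frac14\times1$ rectangle rotated by a small angle $\theta\neq0$ has height $\cos\theta+\frac14|\sin\theta|>1$. Hence the motion of $Y_1$ is a horizontal translation by $O(\eta)$. Let $Q'$ be the corresponding translate of $Q_0$.

All points of $S\setminus Q'$ near $Q'$ belong to the image of $Y_1$. Every other piece is connected and is the closure of its interior, so its image is either contained in $Q'$ or disjoint from it. By Step 3, all extra pieces land inside $Q'$.

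In particular, the extra pieces have diameter below $1/100$ and stay close to $P_0$. Every $Y_j$ therefore contains the paths of (L2) and is too large to fit in $Q'$. So the $k_0$ extra pieces tile $Q'$.

By Step 1, the $Y_j$ reach only to height $O(\eta)$ in $P_0$. For small $\eta$, Lemma 4(b) applies and gives a state. By Lemma 2 and Theorem 3, $N\in E$. ∎

## 4 Vertex Counts

In this section pieces are polygons and $k$ is the constant of Theorem 1.

**Corollary.** *(a) $k$-Piece Squaring is complete for the recursively enumerable sets.*

*(b) No computable function of the input size bounds the number of vertices needed in a $k$-piece dissection into the square, when one exists.*

*(c) No algorithm, of any running time, approximates the minimum number of pieces within a factor less than $1+1/k$.*

*Proof.* For each $m$, the existence of a dissection with at most $m$ vertices in total is a first-order sentence over the reals, and so is decidable [14]. Trying all $m$ shows that the problem is recursively enumerable, and Theorem 2 gives hardness. A computable bound on $m$ would make the problem decidable. So would an approximation as in (c), since it distinguishes at most $k$ pieces from at least $k+1$. ∎

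## 5 Conclusion and Open Questions

The least number of pieces needed to square a polygon cannot be computed. Three questions remain.

**1.** Our constant $k$ is enormous, and we have not estimated it. What is the smallest $k$ for which $k$-Piece Squaring is undecidable?

**2.** Our polygons are far from convex. Is the problem decidable for convex input?

**3.** Can the minimum number of pieces be approximated within some constant factor, given unlimited time?

## A Proportions is Undecidable

*Proof of Theorem 3.* By the Davis–Putnam–Robinson–Matiyasevich theorem [5, 11], there is an integer polynomial $p$ such that $N\in E$ exactly when $p(N,Z_1,\dots,Z_r)=0$ is solvable in positive integers. Move the negative terms to the other side, add 1 to both sides, and name all intermediate results. We obtain an equivalent system over the positive integers. It consists of one equation $Z=N$ and equations of the forms $Z=1$, $Z+Z'=Z''$ and $ZZ'=Z''$.

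Introduce a horizontal variable $a_0$ and a vertical variable $b_0$. For each unknown $Z$ introduce $a_Z$ and $b_Z$, and require $a_Z/a_0=b_Z/b_0$ to be a positive integer. This integer represents $Z$. Translate the equations as follows.

- $Z+Z'=Z''$ becomes $a_Z+a_{Z'}=a_{Z''}$.
- $ZZ'=Z''$ becomes $a_{Z''}/a_{Z'}=b_Z/b_0\in\{1,2,\dots\}$.
- $Z=n$ becomes $a_Z/a_0=b'/b\in\{1,2,\dots\}$, with new vertical variables $b=1/(4n)$ and $b'=1/4$.

A solution of this instance gives an integer solution. Conversely, an integer solution gives a rational one if $a_0=b_0$ is a sufficiently small positive rational. ∎

## B Additional Details for Undecidability

Write $P_e\subset P_0$ and $Q_e\subset Q_0$ for the two copies of stick $e$. Each lies within $O(1)$ of a segment, its axis. After scaling a cluster by $1/L$, its axes converge to segments that meet only at common endpoints.

**Claim.** *For every isometry $g$, all but at most one of the sets $P_e\cap g^{-1}(Q_f)$ have diameter $O(1)$.*

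*Proof.* By the choice of gaps, the nonempty sets involve only one source cluster and one target cluster. Consider the angles between sticks within source clusters, and those within target clusters, including 0 in both lists. By (G) there is $\theta>0$ such that an angle from the first list and one from the second differ by more than $2\theta$ unless both are 0.

If the axes of $g(P_e)$ and $Q_f$ make an angle above $\theta$, the intersection has diameter $O(1)$. If two pairs $(e,f)$ and $(e',f')$ from these clusters both make angles at most $\theta$, then $|\angle(e,e')-\angle(f,f')|\le2\theta$. Both angles are then 0, so $e=e'$ and $f=f'$. ∎

*Proof of Lemma 3.* By the Claim, one copy of $Q_0$ covers more than $O(1)$ area of at most one stick. With fewer than $k_0$ copies, some stick of area $\Omega(L)$ has only $O(1)$ area covered. ∎

*Proof of Lemma 4(a).* For a link with profile $\varphi$, replace the block of each cap by $\{\varphi(t)\le u\le3\}$ and the block of each base by $\{-3\le u\le\varphi(t)\}$. On each bar, replace every port by the graph of its input. Since the state is tame, the results are simple polygons, and they tile $P_0$.

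Translate each stick to its place in $Q_0$, and slide each bar by its shift in addition. By (H), (T) and (F), each bar is now bounded by the graphs of its outputs, so it fits its caps $e_1$. The caps and bases of a link fit each other because they share a profile. ∎

*Proof of Lemma 4(b).* We identify the pieces and their motions, and then read off a state.

*One piece per stick.* A piece $X$ fits in $Q_0$, so it meets at most one source cluster. The set $X\cap P_0$ is connected once we add the foot of that cluster, if $X$ meets the foot. By the Claim, this connected set is covered by boundedly many compact sets, all but one of diameter $O(1)$. So it lies within $O(1)$ of a single stick.

The midpoints of all $k_0$ sticks are covered. We can therefore label the pieces $X_e$, one for each stick. Then $X_e$ contains the *middle* of $P_e$, meaning all of it except a part of size $O(1)$ at each end. Let $g_e$ be its motion.

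*The motions.* By the Claim, $g_e$ takes the middle of $P_e$ to within $O(1)$ of one stick $Q_{\pi(e)}$. Hence $\ell_{\pi(e)}\ge\ell_e$.

The pieces have the same total area as $P_0$, so their area outside $P_0$ is $O(1)$. A stick $Q_f$ missed by $\pi$ would therefore receive only $O(1)$ area. So $\pi$ is a permutation. As the lengths are distinct, it is the identity.

Shortening the middle by $O(1)$, we see that $g_e$ maps it into $Q_e$, and maps its midpoint to within $O(1)$ of the midpoint of $Q_e$. A long rectangle fits in a strip of the same width only if the two are aligned. So $g_e$ maps the infinite strip containing the handle, or bar, onto the corresponding strip.

For a cap or base, the knob must then go onto the knob. The knob is scalene, so $g_e$ is the translation that takes handle to handle.

*The pieces tile $P_0$.* A piece $X_e$ that leaves $P_0$ meets a foot. This foot must be the far end of its own handle. Near that end, $g_e^{-1}(Q_0)$ coincides with $P_e$, so the connected set $X_e$ cannot continue beyond it. Thus all pieces lie in $P_0$, and by area they tile it. Each piece lies in the cluster of its own stick, both before and after the motion.

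*Profiles.* Fix a link and work in its coordinates. Put $\delta=\mathbf 1_{X_{e_2}}-\mathbf 1_{e_2}$. Each of the clusters $e_1\cup e_2$, $e_2\cup e_3$, $e_3\cup e_4$ and $e_4\cup e_5$ is tiled by its two pieces. Therefore
$$\mathbf 1_{X_{e_i}}-\mathbf 1_{e_i}=(-1)^i\delta\qquad(i=1,\dots,5),$$
where $e_5$ has its unchanged block. So $\delta$ can be positive only on $e_1\cap e_3$ and negative only on $e_2\cap e_4$. By (2), it vanishes outside $[0,1]\times[-3,3]$. Define $\varphi(t)=\int\delta(t,u)\,du$.

Now fix a bar $B$, say horizontal, with piece $X$ and motion $g$. Use the coordinates of $B$ in both of its clusters, and subtract the cap pieces from these clusters. This shows that $\mathbf 1_X-\mathbf 1_B$ and $\mathbf 1_{g(X)}-\mathbf 1_B$ are sums of one term per port. Each term vanishes outside the rectangle reaching distance 5 to either side of its port. Its integral along the normal is the input for $X$, and the output for $g(X)$. The offset in the input comes from the changed block of $e_5$.

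*The bar slides.* The motion $g$ preserves the strip $\mathbb R\times[-w,0]$, so it permutes the rows and their ends. In both $X$ and $g(X)$, the right ends of the rows differ by at most 10, while the left end of the top row lies at least 40 beyond the other left ends. So $g$ is a translation along the strip, by some $s$ with $|s|\le10$.

*The conditions.* Both shapes contain $[-50,-5]\times[-w,0]$. The part of a horizontal slice of $g(X)$ to the right of $x=-25$ has length $25+\mathrm{out}$. Computed from $X$, its length is $25+\mathrm{in}+s$. This is (H), and (T) follows in the same way.

Within distance 50 of a flank group, the vertical slices of $X$ and $g(X)$ have lengths $w+\mathrm{in}$ and $w+\mathrm{out}$. Since $|s|\le10$, this gives (F).

Finally, suppose that a flank input is at most $-w$ almost everywhere. Then $X$ has area zero in the open vertical strip through that port. Being the closure of its interior, $X$ misses the strip. But it has points on both sides, which contradicts connectivity. This proves (N). ∎
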